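# Median String and Multiple Alignment: Sketching, Sampling and Approximation Schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every fixed $\epsilon>0$, the median string problem under edit distance can be approximated within a factor $1+\epsilon$ in deterministic time $2^{n^{o(1)}}$, where $n$ is the input length. We also show the same for sum-of-pairs multiple sequence alignment with unit costs. Neither the alphabet nor the number of strings is restricted. As far as we know, no ratio bounded away from $2$ was previously achievable in such time. It follows that neither problem is APX-hard unless the Exponential Time Hypothesis fails, which answers a long-standing question. The algorithm solves the problem exactly on $n^{o(1)}$ of the input strings. Its analysis rests on a short sketch of the unknown solution.

## 1 Introduction

This paper concerns two classical ways of combining many strings. The input consists of strings $x_1,\dots,x_m$ over an alphabet $\Sigma$, and its length is $n=\sum_i(|x_i|+1)$. We write $ed$ for edit distance, with insertions, deletions and substitutions of cost one.

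- *Median String.* Find a string $y$ that minimizes $\sum_i ed(y,x_i)$. The problem is also called consensus alignment or star alignment.
- *Multiple Alignment.* Insert gap symbols "$-$" into the strings so that they have equal length. Minimize the sum of the Hamming distances over all pairs of resulting rows.

**Motivations.** Multiple alignment is a basic step in comparing biological sequences, and the median string is the natural consensus of a set of noisy copies. Both problems are NP-hard, and both have simple $2$-approximations that use one input string as the center [Gus93]. For three decades it has been open whether they are APX-hard or can be approximated arbitrarily well; see, for example, [JKL00, LMW00, Jus01].

**Our Results.** Let $d=m^{-2}\sum_{i,j}ed(x_i,x_j)\le n$ be the average distance between input strings. Table 1 compares our bounds with earlier ones.

1. Both problems have deterministic $(1+\epsilon)$-approximation algorithms with running time $n^{d^{o(1)}\log n}\le 2^{n^{o(1)}}$ (Theorem 9).
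2. Under the Exponential Time Hypothesis (ETH) [IP01], there is no constant factor larger than one within which either problem is NP-hard to approximate (Corollary 10).

The second item settles the APX-hardness question in the negative, assuming ETH. We do not obtain a polynomial-time scheme, and whether one exists remains open.

| problem | ratio | running time | ref. |
|---|---|---|---|
| median string | $1$ | $n^{O(m)}$ | [San75] |
| | $1$ | $n^{O(d+1)}$ | enumeration |
| | $2-2/m$ | $\mathrm{poly}(n)$ | [Gus93] |
| | $1+\epsilon$ | $n^{d^{o(1)}\log n}$ | **new** |
| multiple alignment | $1$ | $n^{O(m)}$ | dynamic programming |
| | $2-c/m$, any fixed $c$ | $\mathrm{poly}(n)$ | [BLP97] |
| | $1+\epsilon$ | $n^{d^{o(1)}\log n}$ | **new** |

*Table 1: Algorithms for unrestricted inputs, with $\epsilon$ fixed.*

**Related Work.**

*Hardness.* NP-hardness of the two problems was established in a series of papers that includes [WJ94, HC00, Eli06]. APX-hardness is known for certain non-metric scoring schemes [WJ94, Jus01], and for alignment with weights on the pairs of rows [Man03]. These results do not cover unit costs.

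*Approximation.* The closest work is by Li, Ma and Wang [LMW00]. They gave polynomial-time schemes for both problems when the alignment is confined to a band of constant width, or has a bounded average number of gaps per string. Our Lemma 1 follows their idea of replacing a column by a sample of its entries. For the Ulam metric on permutations, Chakraborty, Das and Krauthgamer [CDK21] broke the factor $2$ for the median.

*Two strings.* Belazzougui and Zhang [BZ16] gave the first sketch of size $\mathrm{poly}(D\log n)$ for edit distances up to $D$. Koucký and Saks [KS24] reduced the size to $D\cdot n^{o(1)}$. Subsampling a tree of substrings goes back to Andoni, Krauthgamer and Onak [AKO10], who obtained a polylogarithmic approximation. Mao and Rubinstein [MR26] obtained a $(1+\epsilon)$-approximation in slightly subquadratic time, and we take from them the idea that an alignment is almost straight at most scales.

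An almost-linear-time scheme for two strings was recently announced in [OAI26]. We use no result from it. Its techniques may overlap with those of Section 3, and our claim of novelty concerns the results on many strings.

**Techniques Overview.**

*From sketches to samples.* The common parts of two close strings never have to be described. In [BZ16], for example, an optimal alignment is recovered from a hierarchical structure that locates the differences, together with a content structure that lists them. We apply a similar description to a string that nobody holds, namely the optimal median $y$. It lies within $D=O(d)$ edits of some input string $z$.

Suppose that $S$ bits of this description were enough to estimate $ed(y,x)$ within $\epsilon D$ for a typical input string $x$. Then all candidate medians together would behave like a family of $2^S$ functions of $x$, and $O(S/\epsilon^2)$ random input strings would evaluate all of them at once. This is the familiar link between one-way communication and sample complexity [KNR99]. Exact sketches need $\Omega(D)$ bits, which gains nothing over enumeration. We show that $D^{o(1)}\log n$ bits suffice for an estimate.

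*The sketch.* We place the edits at the leaves of a $B$-ary tree of height $h$. Each node has a table of approximate costs against the substrings of $x$. If a node looks at only a few of its children, it makes an error, and these errors add up over the $h$ levels.

We therefore compute $K$ decreasing tables at each node. Table number $k$ may read tables $1,\dots,k-1$ of all children accurately, but table $k$ of only a few. A rule from online learning, optimistic regularized leader [RS13], chooses how to split the substring among the children. Sampling only the latest correction is in the spirit of multilevel Monte Carlo [Gil08].

Where the alignment is almost straight, a node loses only $o(1)$ over all $K$ rounds together. Hence $K=o(h)$ rounds suffice. A chain of recursive calls then visits all children at only $K$ of its $h$ levels, so the sketch is short.

**Notations.** We write $x(i..j]$ for the letters of $x$ in positions $i+1,\dots,j$. The function $\log$ has base $2$, while the entropy $\mathrm{Ent}$ and the divergence $\mathrm{KL}$ use natural logarithms. We may assume that $\Sigma$ contains only letters of the input. We divide the median objective by $m$ and the alignment objective by $m^2$, and write $OPT$ for the resulting optimum.

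## 2 Preliminaries

We collect four elementary tools. Their proofs are in Appendix A.

**Templates.** Let $\Omega\supseteq\Sigma$ be a finite alphabet with a cost function $w:\Omega\times(\Sigma\cup\{-\})\to[0,1]$. For $b\in\Sigma$ we require $w(b,a)=0$ if $a=b$, and $w(b,a)=1$ otherwise. A *template* is a string $y\in\Omega^*$.

An alignment of $y$ with $x\in\Sigma^*$ is a non-crossing matching. It pays $w(\gamma,a)$ for a matched pair, $w(\gamma,-)$ for an unmatched symbol of $y$, and $1$ for an unmatched letter of $x$. Let $cost(y,x)$ be the minimum payment, and let $avg(y)=\frac1m\sum_i cost(y,x_i)$. For $y\in\Sigma^*$ we have $cost(y,x)=ed(y,x)$. Between two templates, $ed$ means ordinary edit distance over $\Omega$.

**Lemma 1.** *Fix an integer $\kappa\ge3$. For each of the two problems there is a pair $(\Omega,w)$, computable in polynomial time and with $|\Omega|\le n^\kappa$, such that:*

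1. *Any template $y$ can be turned in polynomial time into a solution of value at most $avg(y)$.*
2. *$d/2\le OPT\le d$.*
3. *There are an input string $z$ and a template $y^*$ with $ed(y^*,z)\le6\kappa d$ and $avg(y^*)\le(1+3/\kappa)OPT$.*

**Windows.** It is convenient to allow substrings of $x$ with arbitrary integer endpoints. Consider the graph on the pairs $(e,i)$, where $0\le e\le|y|$ and $i\in\mathbb Z$, with these edges:

- $(e,i)\to(e,i\pm1)$, of cost $1$;
- $(e-1,i)\to(e,i)$, of cost $w(y[e],-)$;
- $(e-1,i-1)\to(e,i)$, of cost $w(y[e],x[i])$, for $1\le i\le|x|$.

Let $dist(y;i,j)$ be the distance from $(0,i)$ to $(|y|,j)$.

**Lemma 2.** *For every $x$ the following hold.*

1. *$dist(yy';i,j)=\min_l\,[dist(y;i,l)+dist(y';l,j)]$.*
2. *Changing $i$ or $j$ by one, or making one edit in $y$, changes $dist(y;i,j)$ by at most $1$.*
3. *If $z\in\Sigma^*$, then $dist(z;i,j)\ge\bigl|j-i-|z|\bigr|$.*
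4. *$dist(y;0,|x|)=cost(y,x)$.*

**Regularized Minima.** The next lemma says that an entropy-regularized minimizer captures almost all of a nearly uniform decrease in the costs.

**Lemma 3.** *Let $\mathcal P$ be a finite nonempty set of $B$-tuples, let $f:\mathcal P\to\mathbb R$, and let $\eta>0$ and $0\le\theta\le1$. For each coordinate $c$, let $\Delta_c$ be a nonnegative function of that coordinate whose values differ by at most $\theta/\eta$. For a distribution $\pi$ on $\mathcal P$ with marginals $\pi_c$, put*
$$\Phi(\pi)=\mathbb E_\pi f-\frac1{\eta B}\sum_c\mathrm{Ent}(\pi_c),\qquad \Phi'(\pi)=\Phi(\pi)-\frac1B\sum_c\mathbb E_{\pi_c}\Delta_c .$$
*If $\pi$ minimizes $\Phi$, then*
$$\min\Phi'\le\Phi'(\pi)\le\min\Phi'+\theta\,(\min\Phi-\min\Phi').$$

For $B=1$, the Gibbs variational principle gives $\min\Phi=-\frac1\eta\ln\sum_Pe^{-\eta f(P)}$. The minimum is attained at $\pi(P)\propto e^{-\eta f(P)}$.

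**Restoring Monotonicity.**

**Lemma 4.** *Let $a_0\ge\dots\ge a_K$, $0\le\theta\le1$ and $\zeta\ge0$. Suppose that*
$$a_k-\zeta\le A_k\le a_k+\theta(a_{k-1}-a_k)+\zeta\qquad(1\le k\le K).$$
*Then $A'_k=A_k+2(K+1-k)\zeta$ is nonincreasing in $k$, satisfies $A'_k\ge a_k+\zeta$, and*
$$\sum_{k=1}^KA'_k\le\sum_{k=1}^Ka_k+\theta(a_0-a_K)+3K^2\zeta .$$

## 3 Sketching

The goal of this section is the sketch below. It serves only in the analysis of Section 4, so its decoder does not have to be efficient.

**Theorem 5.** *Let $D$ be a sufficiently large power of two and let $z\in\Sigma^*$. Put $\ell=\log\log D$ and $L=\log(|z|+|\Omega|+D)$. There are $S=L\cdot D^{O((\log\ell)/\ell)}$, $\delta=\Theta(1/\ell)$ and a function $est:\{0,1\}^S\times\Sigma^*\to\mathbb R$ such that:*

1. *$|est(\omega,x)-ed(z,x)|\le D$ for all $\omega$ and $x$.*
2. *For every template $y$ with $ed(y,z)\le D$ there is a random string $\omega\in\{0,1\}^S$ such that, for every $x$,*
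$$\mathbb E\,|est(\omega,x)-cost(y,x)|\le\delta\,(D+ed(z,x)).$$

### 3.1 The Algorithm

Let $H=\log D$, so that $\ell=\log H$. The parameters are:

- $B$, the largest power of two not exceeding $H^{1/10}$: the degree of the tree.
- $G$, the power of two in $[H^2,2H^2)$: the resolution of the grids.
- $K=\lceil H/\ell^2\rceil$: the number of rounds.
- $\eta=\ell^3$ and $\lambda=\ell^6$: the regularization parameters of the two phases.
- $\xi=H^{-5}$ and $\zeta=H^{-3}$: error allowances.

**The Tree.** Choose $h$ so that $u=D/B^h\in[B,B^2)$. Then $h=O(H/\ell)$. Cut an edit script from $z$ to $y$ into $B^h$ consecutive parts with at most $u$ edits each. This cuts $z$ and $y$ into $B^h$ corresponding pieces, some possibly empty. We place the pieces at the leaves of a complete $B$-ary tree.

A node $v$ of height $j$ corresponds to a substring $z_v=z(l_v..r_v]$ and a substring $y_v$ of $y$. These satisfy $ed(y_v,z_v)\le\sigma_j$, where $\sigma_j=uB^j$. We also write $\sigma_v$ for $\sigma_j$.

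As in [BZ16], there are two kinds of data. The *position data* of an internal node are the endpoints in $z$ of its children. The *content data* of a leaf are its endpoints and its edits. Each takes $O(B^2L)$ bits. A sketch records its own random choices and the data of the nodes it visits.

Fix $x$, and let $g_j=\max(1,\sigma_j/G)$. A *state* of a node $v$ of height $j$ is a pair $s=(p,q)$ of multiples of $g_j$. Define
$$Y(v,s)=dist(y_v;l_v+p,r_v+q),\qquad Z(v,s)=dist(z_v;l_v+p,r_v+q),$$
$$W(v,s)=\frac{Y(v,s)-Z(v,s)}{\sigma_v},\qquad \rho(s,s')=\frac{2\|s-s'\|_1}{\sigma_v}.$$
By Lemma 2, $|W(v,s)|\le1$ and $|W(v,s)-W(v,s')|\le\rho(s,s')$. The decoder knows $x$ and $z$, so it can compute $Z$ from position data. Its task is to approximate $W$.

**Definition 1 (Split).** A *split* of a state $s=(p,q)$ of an internal node $v$ of height $j$ is a sequence $P=(p_0,\dots,p_B)$ of multiples of $g_{j-1}$ with $p_0=p$ and $p_B=q$. It gives the $c$-th child $v_c$ the state $s_c=(p_{c-1},p_c)$. The split is

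- *straight* if $|p_c-p-c(q-p)/B|\le\ell^{-5}\sigma_{j-1}$ for $0<c<B$;
- *tame* if $|p_c-p|\le H^2\sigma_j$ for $0<c<B$.

Every state has splits of both kinds; for straight splits this holds because $g_{j-1}\le\ell^{-5}\sigma_{j-1}$. The straight splits of $s$ use at most $G^2$ states of each child, and any two of these have $\rho\le8\ell^{-5}$. The tame splits use $H^{O(1)}$ states of each child.

Given tables $Q(c,\cdot)$ for the children, define the *toll* and the *value* of a split by
$$\tau(P)=\frac{\sum_cZ(v_c,s_c)-Z(v,s)}{\sigma_v},\qquad val(P,Q)=\tau(P)+\frac1B\sum_cQ(c,s_c).$$
We extend both linearly to distributions over splits. Let $\tau_{\min}(s)$ be the least toll of a straight split of $s$. Lemma 2(1) shows that $\tau(P)\ge0$, and that
$$val(P,Q)\ge W(v,s)\quad\text{whenever } Q(c,\cdot)\ge W(v_c,\cdot)\text{ for all }c.\tag{1}$$

**Definition 2 (Estimator).** An *estimator* for a table $T$ consists of a random sketch and a decoding rule. The distribution of the sketch does not depend on $x$. The rule uses only $x$, $z$ and the sketch. For every state $s$ it produces a number $\hat T(s)$ with mean $T(s)$ and variance at most $1$.

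To *read $T$ with accuracy $\gamma$*, take $O(\ell/\gamma^2)$ independent sketches, compute a median of means for each entry, and add $\gamma/2$. Then clip the result to a known interval containing $T(s)$. By the Chebyshev and Chernoff bounds, each entry read lies in $[T(s),T(s)+\gamma]$ except with probability $H^{-C}$, for a constant $C$ of our choice.

For a fixed state, each computation below depends on $H^{O(1)}$ entries read in this way. We choose $C$ so that all of them lie in their stated ranges with probability at least $1-\xi$. In that event we say that *the reads succeed*. The same sketches serve all states.

**The Tables.** By induction on the height, we construct tables $V^0(v,\cdot),\dots,V^K(v,\cdot)$ with estimators, maintaining the following.

> *Invariant:* $W\le V^K\le\dots\le V^1\le V^0\equiv2$, and $|V^k(v,s)-V^k(v,s')|\le\rho(s,s')+10\ell^{-5}$.

At a leaf we take $V^k=W$ for $k\ge1$, and the sketch is the content data. Now let $v$ be internal, and write $Q^k(c,\cdot)=V^k(v_c,\cdot)$. Readings of $Q^k$ are clipped to $[-1,2]$.

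Each of the two phases below defines a *raw estimate*, whose variance we will show to be $O(1)$. The table of round $k$ is *defined* as the mean of the raw estimate plus $2(K+1-k)\zeta$. In particular, the tables themselves are not random. Averaging $O(1)$ independent raw estimates and adding this offset gives an estimator.

**Phase I:** This phase produces tables $N^1,\dots,N^K$ from the straight splits. Fix $s$, and regard a split as the tuple of its child states. For a distribution $\pi$ over the straight splits of $s$, let
$$\Phi_k(\pi)=\sum_{i=1}^kval(\pi,Q^i)-\frac1{\eta B}\sum_c\mathrm{Ent}(\pi_c).$$

In round $k$, read $Q^1,\dots,Q^{k-1}$ at all children with accuracy $\xi$. A tilde marks a quantity computed from these readings, and $\tilde Q^0=Q^0$. Let $\pi$ minimize $\tilde\Phi_{k-1}(\pi)+val(\pi,\tilde Q^{k-1})$, with ties broken by a fixed rule. Choose a uniformly random child $c$ and one fresh sketch of $Q^k(c,\cdot)$. The raw estimate is
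$$\tilde\Phi_{k-1}(\pi)-\min\tilde\Phi_{k-1}+\tau(\pi)+\sum_{s'}\pi_c(s')\,\hat Q^k(c,s').\tag{2}$$
Readings of $N^k(s)$ are clipped to $[\tau_{\min}(s)-1,\tau_{\min}(s)+4]$.

**Phase II:** This phase brings in the other splits and restores the invariant. Let
$$F^k(s)=\min\{val(P,Q^{k-1}):P\text{ a tame split of }s\}.$$
Note that $F^k$ uses only the previous round. In round $k$, state $s$ has the following weighted options.

- Two *main options* have values $N^k(s)$ and $F^k(s)$. Their weights sum to $1$ and are proportional to $\exp(-\lambda\sum_{i<k}N^i(s))$ and $\exp(-\lambda\sum_{i<k}F^i(s))$, as in the Hedge algorithm [FS97].
- The *backup options* are the constant $1$, and the values $N^k(s')+\rho(s,s')$ and $F^k(s')+\rho(s,s')$ for all states $s'$ with $\rho(s,s')\le2$. There are $O(G^2)$ of them, and they share a total weight $\xi$ equally.

Let $U^k$ be the vector of option values, and let $\mu^k$ be the vector of weights. Put
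$$f_k(U)=-\frac1\lambda\ln\sum_o\mu^k_o\,e^{-\lambda U_o}.$$
We aim at $f_k(U^k)$.

Read $Q^1,\dots,Q^{k-1}$ and $N^1,\dots,N^{k-1}$ with accuracy $\xi$. These readings give approximations $\tilde F^k$, $\tilde\mu$ and $\tilde f$. Also read $N^k$ with the much coarser accuracy $\ell^{-8}$. Form two versions of $U^k$, both with $\tilde F^k$ in place of $F^k$:

- In $M$, replace $N^k$ by the smaller of the readings of $N^{k-1}$ and $N^k$. If $k=1$, use the reading of $N^1$.
- In $\hat U$, replace $N^k$ by the estimate from one fresh sketch.

Let $\pi$ be the distribution with $\pi_o\propto\tilde\mu_oe^{-\lambda M_o}$. The raw estimate for $V^k(v,s)$ is
$$\tilde f(M)-\sum_o\pi_o\,(M_o-\hat U_o).\tag{3}$$

**The Output.** Let $s_0=(0,q_0)$, where $q_0$ is $|x|-|z|$ rounded down to a multiple of $g_h$. Let $\bar V=\frac1K\sum_{k=1}^KV^k$. Take $\lceil\ell^2\rceil$ independent sketches of each of $V^1,\dots,V^K$ at the root. Average their estimates at $s_0$ and clip the average to $[-1,1]$. Multiply by $D$ and add $ed(z,x)$. The result is $est(\omega,x)$.

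### 3.2 The Analysis

**Correctness.** The first two lemmas carry out the induction. In both we assume that the tables of the children have estimators and satisfy the invariant. Sums over $k$ run from $1$ to $K$.

**Lemma 6.** *The raw estimate (2) has variance $O(1)$, and*
$$\max\{W(v,s),\,\tau_{\min}(s)-1\}\le N^K(s)\le\dots\le N^1(s)\le\tau_{\min}(s)+4 .$$
*Moreover, $\sum_kN^k(s)\le\sum_kval(P,Q^k)+O(\ell^{-2})$ for every straight split $P$ of $s$.*

*Proof.* The entropy term of $\Phi_k$ lies in $[-\beta,0]$, where $\beta=(\ln G^2)/\eta=O(\ell^{-2})$. Define
$$\Psi_k=\min\Phi_k,\qquad \Psi_k^+=\min_\pi\,[\Phi_{k-1}(\pi)+val(\pi,Q^{k-1})].$$
Put $a_k=\Psi_k-\Psi_{k-1}$ for $k\ge1$, and $a_0=\Psi_1^+-\Psi_0$.

If $k\ge1$ and $\pi^*$ minimizes $\Phi_k$, then $\Psi_{k-1}\le\Phi_{k-1}(\pi^*)$ gives
$$val(\pi^*,Q^k)\le a_k.\tag{4}$$
Consequently $\Psi_{k+1}^+\le\Psi_k+a_k$. Since also $Q^k\le Q^{k-1}$, we have
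$$a_k\le\Psi_k^+-\Psi_{k-1}\le a_{k-1}\qquad(k\ge1).\tag{5}$$
By (1) and (4), $a_k\ge\max\{W(v,s),\tau_{\min}(s)-1\}$. Directly from the definition, $a_0\le\tau_{\min}(s)+2+\beta$. Thus $a_0-a_K\le4$.

Condition on the readings of round $k$. Let $\tilde\Phi_k=\tilde\Phi_{k-1}+val(\cdot,Q^k)$, where the last table is the true one. Then the conditional mean of (2) is $\tilde\Phi_k(\pi)-\tilde\Psi_{k-1}$.

Suppose that the reads succeed, and let $\Delta_c=\tilde Q^{k-1}(c,\cdot)-Q^k(c,\cdot)$. On the states used by straight splits, $\Delta_c\ge0$. By the invariant, each true table varies by at most $18\ell^{-5}$ on these states. Hence $\Delta_c$ varies by at most $37\ell^{-5}$. Lemma 3 with $\theta=37\ell^{-2}$ gives
$$\tilde\Psi_k\le\tilde\Phi_k(\pi)\le\tilde\Psi_k+\theta(\tilde\Psi_k^+-\tilde\Psi_k).$$
Each of $\tilde\Psi_{k-1}$, $\tilde\Psi_k$ and $\tilde\Psi_k^+$ is within $K\xi$ of its true value. By (5), the conditional mean is therefore within $O(K\xi)$ of the interval $[a_k,\ a_k+\theta(a_{k-1}-a_k)]$.

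Whether or not the reads succeed, all tables lie in $[-1,2]$. So $\tilde\Phi_k(\pi)$ is within $3$ of $\tilde\Psi_k^+=k\tau_{\min}(s)+O(K)$, and $\tilde\Psi_{k-1}=(k-1)\tau_{\min}(s)+O(K)$. The conditional mean is thus always within $O(K)$ of $a_k$. It follows that the unconditional mean is within $O(K\xi)\le\zeta$ of the same interval.

The conditional variance is at most $5$. The variance of the conditional mean is $O(1+K^2\xi)=O(1)$. This proves the variance bound.

Lemma 4 now gives the monotonicity, the bounds on $N^k(s)$, and $\sum_kN^k(s)\le\sum_ka_k+O(\ell^{-2})$. Finally, evaluating $\Phi_K$ at the point mass on $P$ gives
$$\sum_ka_k=\Psi_K-\Psi_0\le\sum_kval(P,Q^k)+\beta.\qquad\blacksquare$$

**Lemma 7.** *The raw estimate (3) has variance $O(1)$, the tables $V^k(v,\cdot)$ satisfy the invariant, and*
$$\sum_kV^k(v,s)\le\min\Bigl\{\sum_kN^k(s),\ \sum_kF^k(s)\Bigr\}+O(\ell^{-2}).$$

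*Proof.* Let $b_k=f_k(U^k)$. For the first round, define $U^0=U^1+1$ and $b_0=b_1+1$.

The vectors $U^k$ are nonincreasing in $k$, by Lemma 6 and the invariant at the children. For $k\ge2$, let $X_o=e^{-\lambda U_o^{k-1}}$ on the two main options. Their weights satisfy
$$\sum_o\mu_o^kX_o=\frac{\sum_o\mu_o^{k-1}X_o^2}{\sum_o\mu_o^{k-1}X_o}\ge\sum_o\mu_o^{k-1}X_o$$
by Cauchy–Schwarz. The backup weights do not change. Hence
$$b_k\le f_k(U^{k-1})\le b_{k-1}\qquad(k\ge1).\tag{6}$$

Dropping the backup options can only increase $b_k$, and the resulting sum over $k$ telescopes:
$$\sum_kb_k\le-\frac1\lambda\ln\frac{e^{-\lambda\sum_kN^k(s)}+e^{-\lambda\sum_kF^k(s)}}2\le\min\Bigl\{\sum_kN^k(s),\sum_kF^k(s)\Bigr\}+\frac1\lambda.\tag{7}$$

Let $E^k(s)$ be the least entry of $U^k$. We have $N^k,F^k\ge W\ge-1$, so a state $s'$ with $\rho(s,s')>2$ could not beat the constant option. Therefore
$$E^k(s)=\min\Bigl\{1,\ \min_{s'}\bigl[\min\{N^k(s'),F^k(s')\}+\rho(s,s')\bigr]\Bigr\},$$
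where $s'$ ranges over all states. It follows that $W(v,s)\le E^k(s)\le1$ and $|E^k(s)-E^k(s')|\le\rho(s,s')$.

The total weight is $1+\xi$, and the value $E^k(s)$ is attained by a backup option of weight $\Omega(H^{-9})$. Thus
$$E^k(s)-\xi\le b_k\le E^k(s)+9\ell^{-5}.\tag{8}$$
In particular, $b_0-b_K\le4$.

Condition on the readings. Let $\tilde U$ be the conditional mean of $\hat U$, which uses $\tilde F^k$ and the true $N^k$. If the reads succeed, then
$$0\le M-\tilde U\le\ell^{-8},\qquad M\le U^{k-1}+\xi,\qquad |\tilde U-U^k|\le\xi$$
in every coordinate. Each weight is correct up to a factor $e^{\pm\lambda K\xi}$, so $|\tilde f-f_k|\le K\xi$.

Apply Lemma 3 with one coordinate, parameter $\lambda$, costs $M_o-\frac1\lambda\ln\tilde\mu_o$, decrease $M-\tilde U$ and $\theta=\ell^{-2}$. It shows that the conditional mean of (3) lies between
$$\tilde f(\tilde U)\qquad\text{and}\qquad\tilde f(\tilde U)+\theta\bigl(\tilde f(M)-\tilde f(\tilde U)\bigr).$$
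Here $\tilde f(\tilde U)=b_k\pm O(K\xi)$. The difference $\tilde f(M)-\tilde f(\tilde U)$ is at most $\ell^{-8}$. By (6), it is also at most $b_{k-1}-b_k+O(K\xi)$.

For arbitrary readings, clipping ensures that $M\ge-1$ and $|M-\tilde U|\le5$. Together with the constant option, this bounds the conditional mean by $O(1)$ in absolute value. The conditional variance is at most $1$. So the variance of (3) is $O(1)$, and its mean $A_k$ satisfies
$$b_k-\zeta\le A_k\le b_k+\theta\min\{b_{k-1}-b_k,\ \ell^{-8}\}+\zeta .$$

Lemma 4 and (7) give the monotonicity of $V^1,\dots,V^K$ and the bound on their sum. With (8) we also get $E^k(s)\le V^k(v,s)\le E^k(s)+10\ell^{-5}$, which implies the rest of the invariant. ∎

For every tame split $P$,
$$\sum_kF^k(s)\le\sum_kval(P,Q^{k-1})\le\sum_kval(P,Q^k)+3 .$$
For every split, $val(P,Q^k)\ge-1$, while $V^k\le2$. Combining these facts with Lemmas 6 and 7, and writing $\bar Q=\frac1K\sum_kQ^k$, we obtain
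$$\bar V(v,s)\le val(P,\bar Q)+e(P),\qquad e(P)=\begin{cases}O(\ell^{-2}/K)&\text{if }P\text{ is straight},\\ 4/K&\text{if }P\text{ is tame but not straight},\\ 3&\text{otherwise}.\end{cases}\tag{9}$$

The next lemma supplies splits to which we apply (9). It is proved in Section 3.3.

**Lemma 8.** *Let $\Lambda=3+ed(z,x)/D$. Each node $v$ can be given a state $s_v$ so that the root gets $s_0$, the states of the children of each internal node $v$ come from a split $P_v$ of $s_v$, and:*

1. *$\sum_{v\text{ leaf}}Y(v,s_v)\le cost(y,x)+O(D/H)$.*
2. *The sum of $\sigma_v$ over the nodes whose split is not straight is $O(\Lambda DH^{9/10})$.*
3. *The sum of $\sigma_v$ over the nodes whose split is not tame is at most $\Lambda D/H$.*

Let $R(v)=Z(v,s_v)+\sigma_v\bar V(v,s_v)$. At a leaf, $R(v)=Y(v,s_v)$. At an internal node, (9) says that $R(v)\le\sum_cR(v_c)+\sigma_ve(P_v)$. The values $\sigma_v$ on each level sum to $D$, so
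$$R(\mathrm{root})\le cost(y,x)+D\cdot O\Bigl(\frac1H+\frac h{K\ell^2}+\frac{\Lambda H^{9/10}}K+\frac\Lambda H\Bigr)=cost(y,x)+O(\Lambda D/\ell).$$
The invariant gives $R(\mathrm{root})\ge Y(\mathrm{root},s_0)$. By Lemma 2, $Y(\mathrm{root},s_0)$ and $Z(\mathrm{root},s_0)$ are within $D/G$ of $cost(y,x)$ and $ed(z,x)$, respectively. Hence
$$\Bigl|\bar V(\mathrm{root},s_0)-\frac{cost(y,x)-ed(z,x)}D\Bigr|=O(\Lambda/\ell).$$

The average used in the output has mean $\bar V(\mathrm{root},s_0)$ and variance at most $\ell^{-2}$. The fraction above lies in $[-1,1]$, so clipping cannot increase the error. This proves both items of Theorem 5.

**Complexities.** Let $S(j,k)$ bound the sketch length for each of $V^0,\dots,V^k$ at height $j$. We take all these bounds to be at least $S_0=\Theta(B^2L)$, which covers the cases $j=0$ and $k=0$.

A sketch of $N^k$ contains the position data, $O(1)$ child sketches from round $k$, and $H^{O(1)}$ child sketches from earlier rounds. A sketch of $V^k$ contains $O(\ell^{17})$ sketches of $N^k$, and $H^{O(1)}$ sketches of $N^i$ and $Q^i$ with $i<k$. So for an absolute constant $C'$ we may take
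$$S(j,k)=\ell^{18}\,S(j-1,k)+H^{C'}S(j-1,k-1).$$
Induction gives $S(j,k)\le S_0(2\ell^{18})^jH^{C'k}$. The final sketch therefore has length at most
$$K\lceil\ell^2\rceil\,S(h,K)=L\cdot2^{O(h\log\ell+K\ell)}=L\cdot D^{O((\log\ell)/\ell)}.$$
This completes the proof of Theorem 5, apart from Lemma 8.

### 3.3 Proof of Lemma 8

**Proof Idea.** Follow an optimal alignment of $y$ and $x$, and record its offset from the position in $z$ at each leaf boundary. The slope of this offset over a node is the average of its slopes over the children. A split that is not straight makes those slopes unequal, which increases a convex potential. The potential can increase only by as much as the total variation of the offset.

**The Full Proof.** Let $y_\nu$ and $z_\nu$, for $1\le\nu\le B^h$, be the pieces at the leaves. By Lemma 2, there are integers $i_0=0,i_1,\dots,i_{B^h}=|x|$ with
$$\sum_\nu dist(y_\nu;i_{\nu-1},i_\nu)=cost(y,x).$$
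Let $o_\nu=i_\nu-|z_1\cdots z_\nu|$. Items 2 and 3 of Lemma 2 give $|o_\nu-o_{\nu-1}|\le dist(y_\nu;i_{\nu-1},i_\nu)+u$. Thus the total variation of $(o_\nu)$ is at most $cost(y,x)+D\le ed(z,x)+2D$.

Round $o_\nu$ down to a multiple of $g_j$, where $j$ is the largest height of a node that has boundary $\nu$ as an endpoint. At most $2D/\sigma_j$ boundaries have a given $j$, and each of them moves by at most $\sigma_j/G$. The total movement is $O(hD/G)=O(D/H)$.

Let $s_v$ be the pair of rounded offsets at the endpoints of $v$. Since $g_{j-1}$ divides $g_j$, these are valid states and splits, and the root gets $s_0$. Item 1 follows from Lemma 2(2). The rounded offsets have total variation at most $\Lambda D$.

Let $T_v$ be the variation of the rounded offsets inside $v$. On each level, $\sum_vT_v\le\Lambda D$. If $P_v$ is not tame, then $T_v>H^2\sigma_v$. Summing over at most $H$ levels proves item 3. In the same way, the nodes with $T_v>B\sigma_v$ contribute at most $h\Lambda D/B=O(\Lambda DH^{9/10})$ to the sum in item 2.

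It remains to consider the nodes with $T_v\le B\sigma_v$. For $s_v=(p,q)$, define the slope $\alpha_v=(q-p)/\sigma_v$. Let $\varphi(\alpha)=\sqrt{1+\alpha^2}$. The slope of an internal node is the mean of the slopes of its children, so
$$J_v=\frac1B\sum_c\varphi(\alpha_{v_c})-\varphi(\alpha_v)\ge0 .$$
Telescoping, and using $1\le\varphi(\alpha)\le1+|\alpha|$, gives $\sum_v\sigma_vJ_v\le\Lambda D$.

Suppose that $T_v\le B\sigma_v$ and that $P_v$ is not straight. Then $\sum_c|\alpha_{v_c}-\alpha_v|>\ell^{-5}$, and hence
$$\frac1B\sum_c(\alpha_{v_c}-\alpha_v)^2\ge\ell^{-10}B^{-2}.$$
All these slopes lie in $[-B^2,B^2]$, where $\varphi''\ge B^{-6}/3$. Therefore $J_v\ge\ell^{-10}B^{-8}/6$. Such nodes contribute at most $6\Lambda D\ell^{10}B^8=O(\Lambda DH^{9/10})$, which proves item 2. ∎

## 4 Approximation Schemes

We now derive the main result from the sketch.

**Theorem 9.** *For every fixed $\epsilon\in(0,1)$, Median String and Multiple Alignment have deterministic $(1+\epsilon)$-approximation algorithms with running time $n^{O(t)}$, where*
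$$t=O_\epsilon(\log n)\cdot\hat d^{\,O(\log\log\log\hat d/\log\log\hat d)},\qquad\hat d=\max(d,16).$$
*In particular, the running time is $2^{n^{o(1)}}$.*

**Corollary 10.** *If approximating either problem within some constant factor larger than one is NP-hard, then 3-SAT instances of size $N$ can be solved in time $2^{N^{o(1)}}$. Hence, under ETH, neither problem is APX-hard.*

The corollary follows by composing the polynomial-time reduction with Theorem 9. APX-hardness would supply such a reduction by the PCP theorem.

### 4.1 The Algorithm

Let $\kappa=\lceil6/\epsilon\rceil$, and take $(\Omega,w)$ from Lemma 1. Compute $d$. Let $D_0=D_0(\epsilon)$ be a sufficiently large constant.

If $6\kappa d\le D_0$, the candidates are all templates within $6\kappa d$ edits of an input string.

Otherwise, let $D$ be the power of two in $[6\kappa d,12\kappa d)$. Take $S$ and $\delta$ from Theorem 5, with $n$ in place of $|z|$, and set $t=\lceil2(S+3)/\delta^2\rceil$. Consider every input string $z$ and every $t$-tuple $(X_1,\dots,X_t)$ of input strings, with repetitions allowed. For each choice, compute a candidate template $\hat y$ that minimizes
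$$\sum_{i=1}^tcost(\hat y,X_i)\qquad\text{subject to}\quad ed(\hat y,z)\le D .$$

In either case, select the candidate with the smallest $avg$ and convert it into a solution by Lemma 1(1).

### 4.2 The Analysis

**Correctness.** We first show that a random tuple evaluates all relevant templates simultaneously.

**Lemma 11.** *Suppose that $avg(z)\le2D$, and let $X_1,\dots,X_t$ be independent uniformly random input strings. With probability at least $1/2$, the candidate $\hat y$ satisfies $avg(\hat y)\le avg(y)+26\delta D$ for every template $y$ with $ed(y,z)\le D$.*

*Proof.* For each $\omega$, the function $x\mapsto est(\omega,x)-ed(z,x)$ takes values in $[-D,D]$. By Hoeffding's inequality, its sample mean and its mean over the input differ by more than $\delta D$ with probability at most $2e^{-t\delta^2/2}$. The union bound over the $2^S$ strings $\omega$ gives failure probability at most $1/4$. By Markov's inequality, the sample mean of $ed(z,\cdot)$ exceeds $8D$ with probability at most $1/4$.

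Fix a sample for which neither event occurs. Let $y$ be any template with $ed(y,z)\le D$, and let $\omega$ be its random sketch. Compare the functions
$$cost(y,x)-ed(z,x)\qquad\text{and}\qquad\mathbb E_\omega\,est(\omega,x)-ed(z,x).$$
By Theorem 5, their means differ by at most $3\delta D$ over the input, and by at most $9\delta D$ over the sample. The two means of the second function differ by at most $\delta D$. So the two means of the first function differ by at most $13\delta D$.

This holds for every such $y$, including $\hat y$. The term $ed(z,x)$ does not depend on $y$, and $\hat y$ minimizes the sample mean. The lemma follows. ∎

Let $z$ and $y^*$ be given by Lemma 1(3). If $6\kappa d\le D_0$, then $y^*$ is itself a candidate. Otherwise, Lemma 2 gives $avg(z)\le avg(y^*)+D\le2D$. By Lemma 11, some candidate satisfies
$$avg(\hat y)\le(1+3/\kappa)OPT+26\delta D\le(1+\epsilon/2+624\,\kappa\delta)\,OPT ,$$
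where we used $D<12\kappa d\le24\kappa\,OPT$. Since $\delta=O(1/\log\log D)$, a large enough $D_0$ makes this at most $(1+\epsilon)OPT$.

**Complexities.** The first case takes polynomial time. In the second case there are $m^{t+1}$ choices, and each candidate is computed by dynamic programming. An entry is indexed by prefixes of $z,X_1,\dots,X_t$ and by the number of edits made to $z$ so far, which is at most $D$. A transition does one of three things:

- It leaves the next letter of one $X_i$ unmatched.
- It deletes the next letter of $z$.
- It appends a symbol of $\Omega$ to the template, choosing which of the $t+1$ strings align their next letter with it.

There are at most $n^{t+1}(D+1)$ entries, each with $O(2^t|\Omega|)$ transitions. The total time is $n^{O(t)}$. Since $D=O_\epsilon(d)$ and $L=O_\epsilon(\log n)$, the value of $t$ is as stated in Theorem 9. ∎

## 5 Concluding Remarks

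We have shown that median string and unit-cost multiple alignment can be approximated arbitrarily well in time $2^{n^{o(1)}}$. Under ETH this rules out APX-hardness for both. The constants in our proof are very large, and the result is of theoretical interest.

Three questions remain. First, can a ratio bounded away from $2$ be achieved in polynomial time? Our result does not exclude a superpolynomial lower bound. Second, does the alignment result extend to every metric scoring scheme? Our reduction uses the fact that unit costs are squared Euclidean distances. Third, is there a similar scheme for the center string problem, which minimizes the maximum distance? A uniform sample controls averages, so it does not suffice there.

## A Missing Proofs in the Preliminaries

### A.1 Proof of Lemma 1

For Median String take $\Omega=\Sigma$, so that item 1 is immediate. The triangle inequality gives $d\le2\,OPT$, and the best input string gives $OPT\le d$. For item 3, take an optimal median $y^*$ and the input string $z$ closest to it.

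For Multiple Alignment, identify each $a\in\Sigma\cup\{-\}$ with a unit vector $e_a$. Let $\Omega$ consist of the averages of $\kappa$ such vectors, other than $e_-$. Put $w(\gamma,a)=\frac12\|\gamma-e_a\|_2^2$, which lies in $[0,1]$ and has the required values on $\Sigma$.

Consider a column with entries $a_1,\dots,a_m$ and empirical distribution $p$. It contributes $\frac12(1-\|p\|_2^2)$ to the normalized objective. For every vector $\gamma$,
$$\frac1m\sum_i\frac12\|\gamma-e_{a_i}\|_2^2=\frac12(1-\|p\|_2^2)+\frac12\|\gamma-p\|_2^2 .\tag{10}$$

Given a template $y$, align each $x_i$ optimally with it. Make one column for each symbol of $y$, and a separate column for each unmatched letter. Apply (10) to every column, taking $\gamma=e_-$ for columns of the second kind. The left sides sum to $avg(y)$, which proves item 1.

Using the best input string as the template gives $OPT\le d$. The Hamming distance between two rows is at least the edit distance between their strings, so $OPT\ge d/2$.

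For item 3, take an optimal multiple alignment and sample $\kappa$ rows independently and uniformly. In each column let $\gamma$ be the average of the sampled entries. Let $y^*$ be the sequence of these averages, omitting those equal to $e_-$. Let $z$ be the string of the first sampled row. By (10),
$$avg(y^*)\le OPT+\frac12\sum_{\text{columns}}\|\gamma-p\|_2^2 ,$$
and the last term has expectation $OPT/\kappa$.

Also, $ed(y^*,z)$ is at most the number of columns in which the sampled rows are not unanimous. That number has expectation at most $\kappa\sum_{\text{columns}}(1-\|p\|_2^2)=2\kappa\,OPT$. By Markov's inequality, with probability at least $1/3$ both quantities are at most three times these bounds. ∎

### A.2 Proof of Lemma 2

Item 1 follows by cutting a path in row $|y|$.

For item 2, moving an endpoint costs one horizontal edge. Substituting a template symbol changes the cost of one edge by at most $1$. Inserting a symbol adds one vertical edge. Deleting a symbol removes a vertical edge, or replaces a diagonal edge by a horizontal one. Each change adds at most $1$, and each has an inverse of the same kind.

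For item 3, only horizontal and vertical edges change $i-e$. Each changes it by one and costs $1$.

For item 4, every alignment is a path of the same cost. Conversely, take a path from $(0,0)$ to $(|y|,|x|)$. For each $1\le i\le|x|$, mark its first step from column $i-1$ to column $i$. The unmarked rightward steps are as many as the leftward steps.

Delete all unmarked horizontal steps, and replace each unmarked diagonal step by a vertical one. Each replacement adds at most $1$, which is paid for by a deleted leftward step. The result is an alignment of no greater cost. ∎

### A.3 Proof of Lemma 3

The marginal $\pi_c$ is positive on every value that occurs in coordinate $c$. Otherwise, moving towards the uniform distribution on $\mathcal P$ would decrease $\Phi$ with infinite slope. First-order optimality therefore gives, for every $\pi'$,
$$\Phi(\pi')\ge\Phi(\pi)+\frac1{\eta B}\sum_c\mathrm{KL}(\pi'_c\,\|\,\pi_c).$$
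The Gibbs variational inequality says that
$$\mathbb E_{\pi'_c}\Delta_c-\frac1\eta\mathrm{KL}(\pi'_c\,\|\,\pi_c)\le\frac1\eta\ln\mathbb E_{\pi_c}e^{\eta\Delta_c}.$$

Write $\Delta_c$ as its minimum, which is nonnegative, plus a function with values in $[0,\theta/\eta]$. Since $e^r\le1+(1+\theta)r$ for $0\le r\le\theta$, the right side is at most $(1+\theta)\,\mathbb E_{\pi_c}\Delta_c$.

Put $X=\frac1B\sum_c\mathbb E_{\pi_c}\Delta_c$. We have shown that $\min\Phi'\ge\min\Phi-(1+\theta)X$, while $\Phi'(\pi)=\min\Phi-X$. Hence $\Phi'(\pi)-\min\Phi'\le\theta X$. Finally, $X=\min\Phi-\Phi'(\pi)\le\min\Phi-\min\Phi'$. ∎

### A.4 Proof of Lemma 4

For $k\ge2$ we have $A_k\le a_{k-1}+\zeta\le A_{k-1}+2\zeta$, so $A'_k\le A'_{k-1}$. Also $A'_k\ge A_k+2\zeta\ge a_k+\zeta$. Summing the upper bounds on $A_k$, the differences $a_{k-1}-a_k$ telescope. The remaining terms total $K\zeta+K(K+1)\zeta\le3K^2\zeta$. ∎
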